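\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\title{When full group $C^*$-algebras have no projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22D25, 22D55, 46L05}

\begin{document}

\begin{abstract}
We prove that the full $C^*$-algebra of a torsion free group with the Haagerup property has no idempotents other than $0$ and $1$. The reason is that, for every countable group $G$ with this property, $C^*(G)$ and $C^*_r(G)$ are the end fibers of a continuous field over an interval. It also follows that $C^*(G)$ is stably finite. By related arguments, we show that $C^*(G)$ is quasidiagonal if $G$ is in addition residually finite, and that ghost projections are compact on every bounded geometry space that embeds coarsely into Hilbert space.
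\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a countable, discrete group and $\lambda:C^*(G)\to C^*_r(G)$ its regular representation. The Kadison--Kaplansky conjecture predicted that $C^*_r(G)$ has no non-trivial projections when $G$ is torsion free. A counterexample was announced recently in \cite{OAI}, but for groups with the Haagerup property the prediction is a theorem of Higson and Kasparov \cite{HK}.

For the full group $C^*$-algebra there is a much older obstruction. An infinite subgroup with property (T) produces a non-zero projection in the kernel of $\lambda$ \cite{AW}. The Haagerup property excludes such subgroups, which leads to the following problem.\footnote{See \cite{Val89} for a survey of idempotent problems in group $C^*$-algebras. We attribute this formulation to Valette from memory.}

\begin{question}\label{question}
Let $G$ be a torsion free group with the Haagerup property. Are $0$ and $1$ the only idempotents of $C^*(G)$?
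\end{question}

We know of no general answer in the literature. The answer is positive in the following cases.
\begin{itemize}
\item Free groups, by Cohen \cite{Coh} and Choi \cite{Cho}.
\item Amenable groups, by \cite{HK}, because then $\lambda$ is injective.
\item Groups for which a multiple of the regular representation can be deformed, continuously in norm on each group element, to a representation with an invariant vector. Such deformations are known for free actions on trees \cite{Cun,JV} and on finite dimensional CAT(0) cube complexes \cite{GH}. They reduce the question to \cite{HK}.
\end{itemize}
For a general group with the Haagerup property, $\lambda$ induces an isomorphism in $K$-theory \cite{HK,Tu}. So a projection in its kernel has class zero. To deduce that the projection is zero one needs stable finiteness of $C^*(G)$, and full group $C^*$-algebras can be infinite (Example \ref{infinite}).

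We call $G$ \emph{amenable-by-Haagerup} if it has an amenable normal subgroup $L$ such that $G/L$ has the Haagerup property. Our main result answers Question \ref{question} for this larger class.

\begin{theorem}\label{main}
Let $G$ be amenable-by-Haagerup. Then no non-zero projection in a matrix algebra over $C^*(G)$ is annihilated by $\lambda$, and $C^*(G)$ is stably finite. If $G$ is torsion free, then $0$ and $1$ are the only idempotents of $C^*(G)$.
\end{theorem}

The class contains the discrete subgroups of $SO(n,1)$ and $SU(n,1)$ \cite{CCJJV}, the countable subgroups of $GL(2,K)$ for every field $K$ \cite{GHW}, and wreath products of groups with the Haagerup property \cite{CSV}. It also contains groups without that property, such as $\Z^2\rtimes SL(2,\Z)$.

Our proof uses a lemma from the oscillation method of Moutzouris \cite{Mou}. In a continuous field over a connected space, a self-adjoint element with finite spectrum has the same norm in all fibers. He applies this to fields over duals of abelian groups, in order to rule out real rank zero for $C^*$-algebras of amenable groups. Our groups need not have suitable abelian subgroups or quotients, and we construct a field in another way.

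\begin{theorem}\label{field}
Let $G$ be amenable-by-Haagerup. There is an increasing family $(I_t)_{t\in[0,1]}$ of ideals of $C^*(G)$, with $I_0=0$ and $I_1=\ker\lambda$, such that $t\mapsto\|a+M_n(I_t)\|$ is continuous for every $n$ and every $a\in M_n(C^*(G))$. If $G$ is not amenable, the ideals $I_t$ are pairwise distinct.
\end{theorem}

In the non-amenable case this gives a continuum of exotic $C^*$-norms in the sense of \cite{BG}. The families of exotic norms in \cite{Oka,SW} come from $\ell^p$-integrable matrix coefficients. Here no rate of decay is needed.

The key step is Proposition \ref{criterion}. For a projection $p$ in $\ker\lambda$, the idea is to alternate two maps: a multiplier that moves a small step toward the regular representation, and compression by an approximation of $p$. The gap in the spectrum of $p$ prevents the errors from accumulating, so the iterates decay slowly. On the other hand, the multiplier vanishes at infinity, and this forces them to decay fast.

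The same estimate on multipliers gives a stronger form of finiteness. Following Dadarlat \cite{Dad}, a group is \emph{quasidiagonal} if it has an injective unitary representation that is quasidiagonal.

\begin{theorem}\label{qd}
Let $G$ be amenable-by-Haagerup. Then $C^*(G)$ is quasidiagonal if and only if $G$ is quasidiagonal. In particular, $C^*(G)$ is quasidiagonal if $G$ is residually finite.
\end{theorem}

In the last section we apply Proposition \ref{criterion} to ghost projections in Roe algebras.

All groups are countable and discrete, and all ideals are closed and two-sided. We write ucp for unital completely positive. A map and its matrix amplifications are denoted by the same letter.

\section{Continuous fields of \texorpdfstring{$C^*$}{C*}-algebras and compact ideals}

Let $A$ be a unital continuous field over $[0,1]$, with evaluations $\pi_t:A\to A(t)$. As in \cite[Section 2]{Mou}, the \emph{oscillation} of $a\in A$ is
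$$\omega(a)=\sup_{s,t\in[0,1]}\big|\,\|\pi_s(a)\|-\|\pi_t(a)\|\,\big|.$$

\begin{lemma}[{\cite[Lemma 2.2]{Mou}}]\label{oscillation}
If $a=a^*\in A$ has finite spectrum, then $\omega(a)=0$.
\end{lemma}
\begin{proof}
The range of $t\mapsto\|\pi_t(a)\|$ is both finite and connected.
\end{proof}

Let $B$ be a unital $C^*$-algebra. An ideal $I$ of $B$ is \emph{compact} if every upward directed family of ideals whose union is dense in $I$ has $I$ as a member. Equivalently, the spectrum of $I$ is compact. The absence of non-zero compact ideals plays a central role in the theory of connective $C^*$-algebras \cite{DP,Gab}.

\begin{lemma}\label{proj_compact}
The ideal generated by a projection $p\in B$ is compact.
\end{lemma}
\begin{proof}
In a family as above, some member $K$ satisfies $\|p+K\|<1$. Since $p+K$ is a projection, $p\in K$.
\end{proof}

A compact ideal need not contain a non-zero projection. The next Lemma provides a substitute. When the ideal is generated by a projection $p$, one can take $x=2p-1$ and $c_1=p$.

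\begin{lemma}\label{gap}
Let $I\neq0$ be a compact ideal of $B$. There are a self-adjoint contraction $x\in B$ with $1$ in its spectrum, and $c_1,\dots,c_r\in I$, such that
$$\sum_{i=1}^r c_i^*xc_i\geq \frac{x}{2}+\frac14 .$$
\end{lemma}
\begin{proof}
For $y\in I_+$, let $K_y$ be the ideal generated by $(y-1)_+$. A representation $\pi$ vanishes on $K_y$ iff $\|\pi(y)\|\leq1$. Hence $K_y\subset K_{y+y'}$ for $y'\in I_+$, and the union of the $K_y$ is dense in $I$. By compactness, $I=K_y$ for some $y$.

Set $u=\min(y,1)$ and $f=(y-1)_+$. Then $uf=f\neq0$, so $1$ is in the spectrum of $u$. Because $f^2$ generates $I$, there are finitely many $b_j,d_j\in B$ with $\|u-\sum_j b_j^*f^2d_j\|<\frac14$. Taking real parts gives
$$u-\frac14\leq\frac12\sum_j\big(b_j^*f^2b_j+d_j^*f^2d_j\big).$$
Let the $c_i$ be the elements $fb_j/\sqrt2$ and $fd_j/\sqrt2$, and put $x=2u-1$. Then $xc_i=c_i$, so
$$\sum_i c_i^*xc_i=\sum_ic_i^*c_i\geq u-\frac14=\frac x2+\frac14. \qedhere$$
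\end{proof}

We now show how to build a field when there are no compact ideals. This is an instance of Koch's theorem on arcs in compact ordered spaces \cite{Koc}; paths of ideals also appear in \cite{Gab}. We include a direct proof.

\begin{proposition}\label{arc}
Let $B$ be separable and let $J$ be an ideal of $B$ that contains no non-zero compact ideal. There is an increasing family of ideals $(I_t)_{t\in[0,1]}$, with $I_0=0$ and $I_1=J$, such that $t\mapsto\|b+M_n(I_t)\|$ is continuous for all $n$ and all $b\in M_n(B)$. If $J\neq0$, the $I_t$ are pairwise distinct.
\end{proposition}
\begin{proof}
Identify an ideal $I$ with the seminorm $\nu_I(b)=\|b+I\|$. Every $C^*$-seminorm on $B$ is of this form. So the ideals form a compact Hausdorff space under pointwise convergence, and inclusion is a closed relation. Let $(b_j)$ be dense in the unit ball of $B$ and set
$$\mu(I)=\sum_{j\geq1}2^{-j}\big(\|b_j\|-\nu_I(b_j)\big).$$
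This function is continuous and strictly increasing, and $\mu(0)=0$. For $I\subset K$ we have
\begin{equation}\label{lip}
0\leq\nu_I(b_j)-\nu_K(b_j)\leq2^j\big(\mu(K)-\mu(I)\big).
\end{equation}

We claim that if $K\subset J$ and $0\leq s\leq\mu(K)$, then some ideal $I\subset K$ has $\mu(I)=s$. Choose $I$ that minimizes $\mu$ on the non-empty compact set $\{I\subset K:\mu(I)\geq s\}$. Suppose that $\mu(I)>s$. Then $I\neq0$, so $I$ is not compact. Thus it is the closure of a directed union of ideals $I_\alpha\subsetneq I$. We have $\nu_{I_\alpha}\to\nu_I$ pointwise, so $s\leq\mu(I_\alpha)<\mu(I)$ for some $\alpha$. This contradiction proves the claim.

For each $m$, descending from $J$ gives a chain $J=I^m_m\supset\dots\supset I^m_0=0$ with $\mu(I^m_k)=k\mu(J)/m$. Let $I_t$ be the limit of $I^m_{\lfloor mt\rfloor}$ along a fixed free ultrafilter on $\N$. The family $(I_t)$ is increasing, has the required endpoints, and satisfies $\mu(I_t)=t\mu(J)$. By (\ref{lip}), $t\mapsto\nu_{I_t}(b)$ is continuous for each $b=b_j$, and hence for each $b\in B$.

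Finally, restriction to a corner is a continuous bijection from the $C^*$-seminorms on $M_n(B)$ to those on $B$. By compactness it is a homeomorphism, which gives continuity for matrices.
\end{proof}

In this situation
\begin{equation}\label{thefield}
A=C([0,1],M_n(B))\big/\{f: f(t)\in M_n(I_t)\text{ for all }t\}
\end{equation}
is a continuous field over $[0,1]$ with fibers $M_n(B/I_t)$. Each element of $M_n(B)$ defines an element of $A$, through the constant function.

\section{Basics on groups and group \texorpdfstring{$C^*$}{C*}-algebras}

A group has the \emph{Haagerup property} if it carries positive definite functions $h_j$, with $h_j(e)=1$, that vanish at infinity and converge pointwise to $1$. We refer to \cite{CCJJV} for background.

If $h$ is positive definite on $G$ and $h(e)=1$, then $g\mapsto h(g)g$ extends to a ucp map $m_h$ on $C^*(G)$, and also to one on $C^*_r(G)$ \cite[Section 2.5]{BO}. In particular, $m_h(\ker\lambda)\subset\ker\lambda$. If $h_j\to1$ pointwise, then $m_{h_j}(a)\to a$ for every $a\in C^*(G)$.

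Let $L\trianglelefteq G$ be amenable. We regard functions on $G/L$ as functions on $G$. For $a\in M_k(\ell^1(G))$ and a coset $q\in G/L$, let $a_q$ be the restriction of $a$ to $q$, extended by zero. Define
$$|a|_1=\sum_{q\in G/L}\|a_q\|,$$
where the norms on the right are taken in $M_k(C^*(G))$. This norm is submultiplicative, and it lies between the $C^*$-norm and $\sum_g\|a(g)\|$. It is invariant under the involution and under conjugation by elements of $G$. If $L$ is trivial, it is the usual $\ell^1$-norm.

\begin{lemma}\label{multiplier}
Let $h$ be a positive definite function on $G/L$ that vanishes at infinity, with $h(e)=1$. For every $\eta>0$ there is $C>0$ such that
$$|m_h(a)|_1\leq\eta|a|_1+C\|\lambda(a)\|$$
for every $k$ and every $a\in M_k(\ell^1(G))$.
\end{lemma}
\begin{proof}
Let $E:C^*_r(G)\to C^*_r(L)$ be the canonical conditional expectation and let $g\in q$. The element $g^{-1}a_q$ is supported on $L$. Since $L$ is amenable, its full and reduced norms agree. Hence
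$$\|a_q\|=\|\lambda(g^{-1}a_q)\|=\|E(\lambda(g^{-1}a))\|\leq\|\lambda(a)\|.$$
We have $|m_h(a)|_1=\sum_q|h(q)|\,\|a_q\|$. So it is enough to take $C$ larger than the number of cosets on which $|h|>\eta$.
\end{proof}

We use the Baum--Connes conjecture only through the following known consequence. Here $\tau$ is the canonical trace of $C^*_r(G)$, which is faithful, and $\Tr$ is the unnormalized trace.

\begin{proposition}\label{integrality}
Let $G$ be torsion free and amenable-by-Haagerup. Then $(\Tr\otimes\tau)(p)\in\Z$ for every projection $p\in M_n(C^*_r(G))$.
\end{proposition}
\begin{proof}
By \cite{HK}, the Baum--Connes conjecture with coefficients holds for $G/L$. It also holds for the preimages in $G$ of the finite subgroups of $G/L$, since these are amenable. By the extension theorem of \cite{Oyo} it holds for $G$. For a torsion free group, surjectivity of the assembly map implies integrality of the trace \cite[Prop. 6.3.1]{Val02}.
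\end{proof}

\section{A class of ideals that contain no compact ideals}

The following Definition records the properties from Section 3 that we need.

\begin{definition}\label{def}
Let $B$ be a unital $C^*$-algebra and $J$ an ideal. We say that $(B,J)$ \emph{admits smoothing} if there are a dense unital *-subalgebra $\A\subset B$, a submultiplicative norm $|\cdot|_1\geq\|\cdot\|$ on $\A$, and ucp maps $m_j:B\to B$ such that:
\begin{enumerate}[label=\roman*.]
\item $m_j(b)\to b$ for every $b\in B$;
\item $m_j(\A)\subset\A$ and $m_j(J)\subset J$ for every $j$;
\item for every $j$ and $\eta>0$ there is $C>0$ with
$$|m_j(a)|_1\leq\eta|a|_1+C\|a+J\|\qquad\text{for all }a\in\A.$$
\end{enumerate}
\end{definition}

Condition (iii) is an inequality of Doeblin--Fortet type. Iterating such inequalities is a standard way to study transfer operators in ergodic theory \cite{ITM}, and we borrow that device. It is essential that $\eta$ can be chosen after $j$.

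\begin{proposition}\label{criterion}
If $(B,J)$ admits smoothing, then $J$ contains no non-zero compact ideal.
\end{proposition}
\begin{proof}
Assume that it contains one, and take $x$ and $c_1,\dots,c_r\in J$ from Lemma \ref{gap}. Choose $a_i\in\A$ close to $c_i$, and $m=m_j$ with $j$ large, so that
$$\Big\|\sum_i a_i^*m(x)a_i-\sum_ic_i^*xc_i\Big\|\leq\frac14
\qquad\text{and}\qquad\sum_i\|a_i+J\|^2\leq\frac14 .$$
Define a completely positive map $T:B\to B$ by
$$T(b)=\sum_i a_i^*m(b)a_i,$$
and set $y_n=T^n(1)\in\A$.

By Lemma \ref{gap} and our choices, $T(x)\geq x/2$. Since $T$ preserves order and $x\leq1$, we get $y_n\geq T^n(x)\geq2^{-n}x$. The spectrum of $x$ contains $1$, so
\begin{equation}\label{lower}
\|y_n\|\geq2^{-n}.
\end{equation}

On the other hand, $m$ induces a contraction of $B/J$. Hence $T$ induces a map of norm at most $1/4$, and $\|y_n+J\|\leq4^{-n}$. Put $\Lambda=1+\sum_i|a_i^*|_1|a_i|_1$ and apply (iii) with $\eta=1/(4\Lambda)$. We obtain a constant $C$ such that
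$$|y_{n+1}|_1\leq\Lambda|m(y_n)|_1\leq\frac14|y_n|_1+\Lambda C4^{-n}\qquad\text{for every }n.$$
By induction,
$$\|y_n\|\leq|y_n|_1\leq\big(|1|_1+4\Lambda Cn\big)4^{-n}.$$
For large $n$ this contradicts (\ref{lower}).
\end{proof}

\section{The Haagerup property and the main result}

In this section $G$ is amenable-by-Haagerup.

\begin{proof}[\textbf{Proof of Theorem \ref{field}}]
Take $\A=\ell^1(G)$ with the norm $|\cdot|_1$ of Section 3. Take $m_j=m_{h_j}$, where the functions $h_j$ witness the Haagerup property of $G/L$. By Lemma \ref{multiplier}, the pair $(C^*(G),\ker\lambda)$ admits smoothing. Now apply Propositions \ref{criterion} and \ref{arc}. For the last assertion, recall that $\ker\lambda=0$ only when $G$ is amenable.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Let $p\in M_n(C^*(G))$ be a projection. View it in the field (\ref{thefield}) provided by Theorem \ref{field}. Its norms in the two end fibers are $\|p\|$ and $\|\lambda(p)\|$. By Lemma \ref{oscillation} they are equal. Thus $\lambda(p)=0$ implies $p=0$.

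Let $v\in M_n(C^*(G))$ be an isometry. The projection $\lambda(1-vv^*)$ has trace zero, so it is zero. Hence $vv^*=1$, and $C^*(G)$ is stably finite.

Finally, let $G$ be torsion free and $p\in C^*(G)$ a projection. By Proposition \ref{integrality}, $\tau(\lambda(p))$ is $0$ or $1$. So $\lambda$ annihilates $p$ or $1-p$, and therefore $p\in\{0,1\}$. Every idempotent in a unital $C^*$-algebra is similar to a projection, which finishes the proof.
\end{proof}

\begin{corollary}
Every non-empty compact open subset of the unitary dual $\widehat G$ contains a representation that is weakly contained in $\lambda$.
\end{corollary}
\begin{proof}
Such a subset is the spectrum of a non-zero compact ideal $I$. By the proof of Theorem \ref{field}, $I\not\subset\ker\lambda$. So some irreducible representation vanishes on $\ker\lambda$ but not on $I$.
\end{proof}

\begin{corollary}
If $G$ is torsion free, then the spectrum of every element of $M_n(C^*(G))$ has at most $n$ connected components.
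\end{corollary}
\begin{proof}
Otherwise, holomorphic functional calculus gives $n+1$ non-zero idempotents with sum $1$. Each is similar to a non-zero projection. By Theorem \ref{main} and Proposition \ref{integrality}, each has trace at least $1$ under $(\Tr\otimes\tau)\circ\lambda$. But these traces add up to $n$.
\end{proof}

The next example shows that Theorems \ref{main} and \ref{qd} fail for general residually finite groups. The observation is not ours; we recall it from recent work of Eckhardt on non-MF groups.

\begin{example}\label{infinite}
Let $G=\Z[\frac12]^3\rtimes(SL(3,\Z)\times\langle t\rangle)$, where $t$ acts as multiplication by $2$. The subgroup $H=\Z^3\rtimes SL(3,\Z)$ has property (T), and $tHt^{-1}\subsetneq H$. Its Kazhdan projection $p$ satisfies $p\leq tpt^{-1}$. The representation on $\ell^2(G/tHt^{-1})$ shows that the inequality is strict. So $C^*(G)$ contains an infinite projection.
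\end{example}

\section{Groups whose full \texorpdfstring{$C^*$}{C*}-algebra is quasidiagonal}

A unitary representation $\rho$ of $G$ on a separable Hilbert space is \emph{quasidiagonal} if there are finite rank projections $Q_j\to1$ strongly with $\|[Q_j,\rho(g)]\|\to0$ for all $g$. Countable direct sums and finite tensor products of such representations are quasidiagonal. In particular, residually finite groups are quasidiagonal.

A separable unital $C^*$-algebra is \emph{quasidiagonal} if it has a sequence of ucp maps into matrix algebras that is asymptotically multiplicative and asymptotically isometric. We use three standard results.
\begin{enumerate}[label=(F\arabic*)]
\item Every faithful unital representation of infinite multiplicity of a quasidiagonal $C^*$-algebra, on a separable space, is quasidiagonal \cite{Voi}.
\item Let $D\subset B(K)$ be a separable unital $C^*$-algebra with no non-zero compact operators. Every ucp map $D\to M_d$ is a pointwise limit of maps $V^*(\cdot)V$, with $V:\C^d\to K$ an isometry \cite[Section II.5]{Dav}.
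\item Let $u$ be a unital, self-adjoint, completely bounded map from an operator subsystem of a unital $C^*$-algebra $D$ to $M_d$. There is a ucp map $D\to M_d$ whose restriction is within $2(\|u\|_{cb}-1)$ of $u$. This is the perturbation result in \cite[Appendix B]{BO}, followed by Arveson's extension theorem.
\end{enumerate}

\begin{lemma}\label{end}
Let $G$ be quasidiagonal, $\theta:C^*_r(G)\to M_d$ a ucp map, $S\subset G$ finite and $\delta>0$. There are a quasidiagonal representation $\rho$ on a space $K$ and an isometry $V:\C^d\to K$ such that $\|V^*\rho(g)V-\theta(\lambda(g))\|\leq\delta$ for $g\in S$.
\end{lemma}
\begin{proof}
Let $\rho_0$ be injective and quasidiagonal, and let $D$ be a positive operator of trace one and trivial kernel on its space. The function $\psi(g)=\frac12+\frac12\Tr(D\rho_0(g))$ is a vector state of $\rho_1=1\oplus\rho_0^{\oplus\infty}$. We have $|\psi(g)|<1$ for $g\neq e$, so $\psi^n$ converges pointwise to the indicator function of $\{e\}$.

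Let $\rho$ be a countably infinite multiple of $\bigoplus_n\rho_1^{\otimes n}$. Then $\rho$ is quasidiagonal and weakly contains $\lambda$. Hence $\theta\circ\lambda$ factors through $\rho(C^*(G))$, and (F2) applies.
\end{proof}

Voiculescu \cite{Voi} transports quasidiagonality along a homotopy of representations. We will use his tridiagonal construction. In place of the homotopy we have the following finite chain, which leads from an arbitrary state to a quasidiagonal representation.

\begin{proposition}\label{chain}
Let $G$ be quasidiagonal and amenable-by-Haagerup. Let $\varphi$ be a state of $C^*(G)$, let $S\subset G$ be finite and symmetric with $e\in S$, and let $0<\delta<1$. For some $N$ there are representations $(\sigma_n,H_n)$ and compact positive contractions $e_n\in B(H_n)$ for $0\leq n\leq N+1$, contractions $W_n:H_n\to H_{n+1}$ for $0\leq n\leq N$, and a unit vector $\xi\in H_0$ with vector state $\varphi$, such that $e_{N+1}$ is a projection and the following have norm at most $10\sqrt\delta$:
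\begin{enumerate}[label=(\alph*)]
\item $[e_n,\sigma_n(g)]$, for $g\in S$;
\item $(\sigma_{n+1}(g)W_n-W_n\sigma_n(g))e_n$, for $g\in S$;
\item $(1-W_n^*W_n)e_n$;
\item $(1-e_{n+1})W_ne_n$ and $(1-e_0)\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the representations.} Choose a normalized positive definite function $h$ on $G/L$, vanishing at infinity, whose GNS triple $(\pi_h,H_h,\xi_h)$ satisfies $\|\pi_h(g)\xi_h-\xi_h\|\leq\delta$ for $g\in S$. Let $(\sigma_0,H_0,\xi)$ be the GNS triple of $\varphi$, and set
$$\sigma_{n+1}=\sigma_n\otimes\pi_h,\qquad W_nv=v\otimes\xi_h.$$
Then (b) and (c) hold. We will stop this sequence at an index $N$ and choose the last link differently.

Let $\mu$ be the uniform probability measure on $S$ and let $w=\sum_{j\geq0}2^{-j-1}\mu^{*j}$. Then $w(e)\geq\frac12$. With $\kappa=2|S|$, we also have $w(s^{-1}g)\leq\kappa w(g)$ for $s\in S$ and $g\in G$. For a trace class operator $D$ on $H_n$, put $\Psi_n(D)=\sum_gw(g)\sigma_n(g)D\sigma_n(g)^*$. Let $p_\xi$ be the projection onto $\C\xi$, and define positive operators of trace one by
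$$D_0=\Psi_0(p_\xi),\qquad D_{n+1}=\Psi_{n+1}(W_nD_nW_n^*).$$
They satisfy
\begin{equation}\label{densities}
p_\xi\leq2D_0,\qquad W_nD_nW_n^*\leq2D_{n+1},\qquad\sigma_n(s)D_n\sigma_n(s)^*\leq\kappa D_n\quad(s\in S).
\end{equation}
The states $\varphi_n=\Tr(D_n\sigma_n(\cdot))$ satisfy $\varphi_n=\varphi_0\circ T^n$, where
$$T(b)=m_h\Big(\sum_gw(g)g^{-1}bg\Big).$$

\emph{Step 2: the contractions.} Choose $R\geq2/\delta^2$ with $\log\kappa/\log R\leq\delta$. Put $\alpha_n=R^{-2n-2}$ and
$$f_n(t)=\frac1{\log R}\int_{\alpha_n}^{R\alpha_n}\frac{t}{t+s}\,\frac{ds}{s},\qquad e_n=f_n(D_n).$$
The function $f_n$ is operator monotone on $[0,\infty)$, with values in $[0,1]$. Directly from the integral,
\begin{equation}\label{cutoff}
f_n(\kappa t)\leq f_n(t)+\delta,\qquad f_n(t)\leq t/\alpha_n,\qquad t(1-f_n(t))^2\leq R\alpha_n.
\end{equation}
In particular $e_n$ is compact. Operator monotonicity and (\ref{densities}) give $\sigma_n(s)e_n\sigma_n(s)^*\leq e_n+\delta$ for $s\in S$. Since $S$ is symmetric, the commutators in (a) have norm at most $\delta$.

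Moreover, $W_ne_n^2W_n^*\leq2D_{n+1}/\alpha_n$. By (\ref{cutoff}),
$$\|(1-e_{n+1})W_ne_n\|^2\leq2R\alpha_{n+1}/\alpha_n=2/R\leq\delta^2.$$
In the same way $\|(1-e_0)\xi\|^2\leq2R\alpha_0\leq\delta^2$. This gives (d).

\emph{Step 3: approaching the regular representation.} Choose $M\in\N$ with $(1+\delta)^{2M}\geq R^5$. Then choose $0<\eta\leq\frac12$ with $\eta|S|^{2M}\leq R^{-5}$, and take $C$ from Lemma \ref{multiplier}. Finally, fix $N\geq1$ with $(1+2C)R^{6-N}\leq1$, and put $\gamma=R^{-2N-3}$.

Averaging over conjugates does not increase $|b|_1$ or $\|\lambda(b)\|$, and $m_h$ does not increase $\|\lambda(b)\|$. So iterating Lemma \ref{multiplier} gives
\begin{equation}\label{iterate}
\|T^N(b)\|\leq\eta^N|b|_1+2C\|\lambda(b)\|\qquad\text{for every }b\in M_k(\ell^1(G)).
\end{equation}
Let $x\in M_k(\C[G])$ be supported on $S$, with $\|\lambda(x)\|\leq1$. Each coefficient of $x$ has norm at most $1$, so $|x|_1\leq|S|$. Set $y=(1+\delta)^{-2}x^*x$ and $b=y^{MN}$. By (\ref{iterate}),
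\begin{equation}\label{moment}
\|(\id\otimes\varphi_N)(b)\|\leq\|T^N(b)\|\leq(1+2C)R^{-5N}\leq\gamma^2.
\end{equation}

Let $P$ be the spectral projection of $D_N$ for $[\gamma,\infty)$. Its rank $d$ is at most $1/\gamma$, and $d\geq1$ because $\|D_N\|\geq2^{-N-1}$. Let $\zeta_1,\dots,\zeta_d$ be an orthonormal basis of $PH_N$ consisting of eigenvectors of $D_N$. The vector state of each $\zeta_i$ is dominated by $\varphi_N/\gamma$. So, for a unit vector $v=\sum_iv_i\otimes\zeta_i$ in $\C^k\otimes PH_N$, inequality (\ref{moment}) gives
$$\|\sigma_N(b)^{1/2}v\|\leq\sum_i\|\sigma_N(b)^{1/2}(v_i\otimes\zeta_i)\|\leq\sqrt\gamma\sum_i\|v_i\|\leq\sqrt{\gamma d}\leq1.$$
By Jensen's inequality, $\langle\sigma_N(y)v,v\rangle\leq1$. That is, $\|\sigma_N(x)v\|\leq1+\delta$.

Since $k$ and $x$ were arbitrary, the unital self-adjoint map $\lambda(g)\mapsto P\sigma_N(g)P$, from the span of $\lambda(S)$ to $B(PH_N)$, has completely bounded norm at most $1+\delta$.

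\emph{Step 4: the last link.} By (F3) and Lemma \ref{end}, there are a quasidiagonal representation $(\rho,K)$ and an isometry $V:PH_N\to K$ such that
$$\|V^*\rho(g)V-P\sigma_N(g)P\|\leq3\delta\qquad(g\in S).$$
We now take $(\sigma_{N+1},H_{N+1})=(\rho,K)$ and $W_N=VP$. By (\ref{cutoff}), $\|(1-P)e_N\|\leq\gamma/\alpha_N\leq\delta$, which is (c).

Fix $g\in S$, and write $U=\sigma_N(g)$ and $Y=\rho(g)W_N-W_NU$. Then $Y^*Y$ is within $6\delta$ of
$$P+U^*PU-PU^*PU-U^*PUP.$$
We have $\|(1-P)e_N\|\leq\delta$ and $\|(1-P)Ue_N\|\leq2\delta$. So, after multiplication by $e_N$ on both sides, each of the four products above is within $3\delta$ of $e_N^2$. Hence $\|Ye_N\|^2\leq18\delta$, which gives (b).

Finally, $\rho$ is quasidiagonal and $W_N$ has finite rank. So there is a finite rank projection $e_{N+1}$ that satisfies (a) and (d).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{qd}}]
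If $C^*(G)$ is quasidiagonal, then so is $G$, by (F1). Conversely, let $G$ be quasidiagonal and take the data of Proposition \ref{chain}. We write $\approx$ for equality up to an error that is bounded in terms of $\delta$ alone and tends to $0$ with $\delta$. In particular, the errors do not depend on $N$.

Set $r_n=(e_n-e_n^2)^{1/2}$. For an operator $Y$ with $\|Y\|\leq2$ we have
$$\|Yr_n\|^2\leq\|Ye_n^{1/2}\|^2\leq2\|Ye_n\|,\qquad\|r_nY\|^2\leq2\|(1-e_n)Y\|.$$
Thus the operators in (b), (c) and (d) remain small if the right factor $e_n$ is replaced by $r_n$ or $e_n^{1/2}$. By polynomial approximation, so do the commutators in (a).

Put $z_0=0$ and $z_{n+1}=W_ne_nW_n^*$. Then
$$e_nz_n\approx z_n,\qquad r_nz_n\approx0,\qquad W_nr_n^2W_n^*\approx z_{n+1}-z_{n+1}^2.$$
Define a compact, self-adjoint, tridiagonal operator $X$ on $H=\bigoplus_{n=0}^{N+1}H_n$ by
$$X_{n,n}=e_n-z_n,\qquad X_{n+1,n}=X_{n,n+1}^*=W_nr_n.$$
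Using $r_{N+1}=0$ for the last diagonal entry, we compute
\begin{align*}
(X^2)_{n,n}&\approx(e_n^2-2z_n+z_n^2)+(z_n-z_n^2)+(e_n-e_n^2)=X_{n,n},\\
(X^2)_{n+1,n}&\approx W_nr_ne_n+W_nr_n-W_ne_nr_n=X_{n+1,n},\\
(X^2)_{n+2,n}&=W_{n+1}r_{n+1}W_nr_n\approx0.
\end{align*}
The norm of a block matrix supported on five diagonals is at most five times the largest norm of an entry. So $X^2\approx X$.

Let $\sigma=\bigoplus_n\sigma_n$ and $g\in S$. By (a) and (b), both $W_nr_n$ and $W_ne_n^{1/2}$ approximately intertwine $\sigma_n(g)$ and $\sigma_{n+1}(g)$. Hence $[X,\sigma(g)]\approx0$. Also $X\xi\approx\xi$, by (d). The spectral projection $Q$ of $X$ for $[\frac12,\infty)$ therefore has finite rank and satisfies
$$[Q,\sigma(g)]\approx0\quad(g\in S),\qquad Q\xi\approx\xi.$$

Let $S$ increase to $G$ and let $\delta\to0$. The compressions $Q\sigma(\cdot)Q$ form an asymptotically multiplicative sequence of ucp maps $\psi_j$ into matrix algebras, with $\liminf_j\|\psi_j(b)\|\geq|\varphi(b)|$ for every $b\in C^*(G)$. If $\varphi(a^*a)=\|a\|^2$, it follows that $\|\psi_j(a)\|\to\|a\|$. Since $\varphi$ was arbitrary, finite direct sums of such maps are approximately multiplicative and approximately isometric on any prescribed finite set. So $C^*(G)$ is quasidiagonal.
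\end{proof}

\section{Spaces where all ghost projections are compact}

Let $X$ be a metric space of \emph{bounded geometry}: for each $r$, the balls of radius $r$ have at most $N_r<\infty$ points. Let $H$ be a Hilbert space. An operator $a=(a_{xy})$ on $\ell^2(X;H)$ has \emph{finite propagation} if there is $r$ such that $a_{xy}=0$ whenever $d(x,y)>r$. Let $\mathcal D$ be the norm closure of these operators. For $H=\C$ this is the uniform Roe algebra $C^*_u(X)$. For $H=\ell^2(\N)$, the finite propagation operators with compact entries generate the Roe algebra $C^*(X)\subset\mathcal D$.

An element $a\in\mathcal D$ is a \emph{ghost} if $\|a_{xy}\|$ vanishes at infinity on $X\times X$. Non-compact ghost projections are behind the counterexamples to the coarse Baum--Connes conjecture in \cite{HLS}. A space that embeds coarsely into Hilbert space can have non-compact ghosts \cite{AGS,RW}. For such spaces, $K$-theoretic arguments exclude non-compact ghost projections on sparse subspaces, that is, on coarse disjoint unions of finite sets \cite{FS,BF,BCL}. Proposition \ref{criterion} removes the restriction to sparse subspaces.

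\begin{theorem}
Let $X$ be a metric space of bounded geometry that embeds coarsely into Hilbert space. Then every ghost projection in $C^*_u(X)$ or $C^*(X)$ has finite rank.
\end{theorem}
\begin{proof}
We may assume that $X$ is infinite. Let $\mathcal G$ be the ideal of ghosts in $\mathcal D$. Let $\mathcal K\subset\mathcal G$ be the closure of the operators with finitely many non-zero entries, which is also an ideal of $\mathcal D$. We show that $(\mathcal D/\mathcal K,\mathcal G/\mathcal K)$ admits smoothing.

For $a$ of finite propagation, set
$$|a|_1=\max\Big\{\limsup_{x\to\infty}\sum_y\|a_{xy}\|,\ \limsup_{y\to\infty}\sum_x\|a_{xy}\|\Big\}.$$
By bounded geometry, this is a submultiplicative seminorm that vanishes when $a\in\mathcal K$. The Schur test, applied after deleting finitely many rows and columns, gives $\|a+\mathcal K\|\leq|a|_1$. So we get a norm as in Definition \ref{def} on the image $\A$ of the finite propagation operators in $\mathcal D/\mathcal K$.

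Let $f$ be a coarse embedding of $X$ into Hilbert space. The kernels
$$h_j(x,y)=\exp(-\|f(x)-f(y)\|^2/j)$$
are positive definite. Their Schur multipliers $m_j$ are ucp maps that preserve finite propagation, $\mathcal K$ and $\mathcal G$. For each $r$, we have $h_j\to1$ uniformly on $\{d(x,y)\leq r\}$. Hence $m_j(a)\to a$ for all $a\in\mathcal D$.

Given $j$ and $\eta>0$, choose $r$ with $h_j(x,y)\leq\eta$ whenever $d(x,y)>r$. The upper limit of $\|a_{xy}\|$ at infinity is at most $\|a+\mathcal G\|$. Therefore
$$|m_j(a)|_1\leq\eta|a|_1+N_r\|a+\mathcal G\|$$
for every $a$ of finite propagation, as required.

By Proposition \ref{criterion} and Lemma \ref{proj_compact}, every projection in $\mathcal G$ lies in $\mathcal K$. An element of $\mathcal K$ with compact entries is compact, so the result follows.
\end{proof}

\end{document}
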